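\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,url}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\ld}{\operatorname{ld}}
\newcommand{\eps}{\epsilon}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\Pp{\mathcal P}\def\Qq{\mathcal Q}\def\Ff{\mathcal F}
\def\Ii{\mathcal I}\def\Jj{\mathcal J}\def\Xx{\mathcal X}

\title[The conjecture of Burr, Erd\H{o}s, Graham, and Li]{Mixed power sets and the conjecture of Burr, Erd\H{o}s, Graham, and Li}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set of positive integers is \emph{strongly complete} if, whichever finite subset is removed, every large integer is a sum of distinct remaining elements. Let $D$ be a finite set of integers greater than $1$, no two of which are powers of the same integer. We prove that the powers of the elements of $D$ form a strongly complete set if and only if
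\[
 \gcd(D)=1\qquad\text{and}\qquad\sum_{d\in D}\frac1{d-1}\ge1 .
\]
This was conjectured by Burr, Erd\H{o}s, Graham, and Li in 1996. The proof rests on a structure theorem for frequencies with few nonzero digits in several bases, and on a coupling argument which bounds their contribution to the number of representations of every integer.
\end{abstract}

\maketitle

\section{Introduction}

For $A\subseteq\N$, let $\FS(A)$ be the set of sums of distinct elements of $A$. One calls $A$ \emph{complete} if $\FS(A)$ contains all large integers, and \emph{strongly complete} if $A\setminus F$ is complete for every finite $F$. These properties are especially delicate for sets of exponential growth, the basic examples being the mixed power sets
\[
 \Pp(D):=\{d^n:d\in D,\ n\ge1\},\qquad D\subseteq\N_{\ge2}.
\]
In 1996 Burr, Erd\H{o}s, Graham, and Li \cite{BEGL} proposed a criterion for these sets; see also Erd\H{o}s Problem \#124 \cite{Bloom}. As formulated by Bergelson and Simmons \cite{BS}, their conjecture says that if no two elements of $D$ are powers of the same integer, then $\Pp(D)$ is strongly complete if and only if $\gcd(D)=1$ and
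\begin{equation}\label{eq:sigma}
 \sigma:=\sum_{d\in D}\frac1{d-1}\ge1 .
\end{equation}
The first condition is clearly necessary. Pomerance observed that the second is necessary when $D$ is finite; see \cite{BEGL} and \cite[Section 1]{Fan}.

Condition \eqref{eq:sigma} ensures that the subset sums have bounded gaps, and the difficulty is to pass from bounded gaps to none. (It disappears if every base may also contribute its zeroth power, since Brown's criterion \cite{Brown} then gives completeness; see \cite{Bloom}.) In \cite{BEGL}, completeness was verified for a few sets, among them $\{3,4,7\}$, and strong completeness was proved when $D$ has positive upper density and $\gcd(D)=1$. Bergelson and Simmons \cite{BS} proved strong completeness when $D$ splits into three parts satisfying \eqref{eq:sigma} and one part with greatest common divisor $1$. Fan \cite{Fan} recently reduced the three parts to two. These results require $\sigma>3$ and $\sigma>2$, respectively. We prove the conjecture for every finite set.

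\begin{thm}\label{thm:main}
Let $D\subseteq\N_{\ge2}$ be a nonempty finite set, no two elements of which are powers of the same integer. Then $\Pp(D)$ is strongly complete if and only if $\gcd(D)=1$ and \eqref{eq:sigma} holds.
\end{thm}

For example, for every $k$, all large integers are sums of distinct powers of $3$, $4$, and $7$ with exponents at least $k$. Infinite sets $D$ are discussed in Remark \ref{rmk:infinite}. We do not treat the multiset variant in which multiplicatively dependent bases contribute repeated terms, and our proof gives no effective bound for the largest missing integer.

Theorem \ref{thm:main} is deduced in Section \ref{S:final} from the following result, which does not need \eqref{eq:sigma}. It applies, for instance, to $D=\{4,5,6,7\}$, for which $\Pp(D)$ is incomplete.

\begin{thm}\label{thm:intervals}
Let $D\subseteq\N_{\ge3}$ be a finite set of pairwise multiplicatively independent integers with $\gcd(D)=1$ and
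\begin{equation}\label{eq:Lambda}
 \sum_{d\in D}\frac1{\log d}>2.145 .
\end{equation}
Let $A$ be a cofinite subset of $\Pp(D)$, let $p\in D$, and let $\eps>0$. There is $c>0$ such that for every large $N$ some interval $\Jj\subseteq[N/2,N]$ of length at least $N^c$ has the following property: for all but $\eps|\Jj|$ integers $M\in\Jj$, the set $\FS(A\cap[1,p^M))$ contains $cp^M$ consecutive integers.
\end{thm}

The proof is Fourier-analytic and faces two obstacles. First, no power saving is known on the minor arcs, because one cannot rule out frequencies with very few nonzero digits in all the bases at once. Second, for small sets such as $\{3,4,7\}$ one does not expect that taking absolute values in the Fourier integral can suffice: the mean of $|\cos|$ is $2/\pi$, and $\log(\pi/2)\sum1/\log d<1$.

In Section \ref{S:structure} we show that the frequencies with about $E$ nonzero digits can be cut out by a well-structured multiplier of norm $e^{o(E)}$. In Section \ref{S:pointwise} we use this to gain a factor $e^{-cE}$ pointwise. The idea is to replace two independent random subsets of $A$ by two noisy copies of one subset. The places where the copies agree and the places where they differ then serve as separate sources of equidistribution. This is where \eqref{eq:Lambda} enters, and the sum in \eqref{eq:Lambda} equals $2.1454\ldots$ for $\{3,4,7\}$. Theorem \ref{thm:intervals} is proved in Section \ref{S:intervals}.

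The main external inputs are theorems of Baker \cite{Baker}, Evertse \cite{Evertse}, and Shmerkin \cite{Shmerkin}. Several ideas have antecedents. Lemma \ref{lem:res} follows Stewart's method \cite{Stewart}. Lemma \ref{lem:generic} is an Erd\H{o}s--Kahane argument in the spirit of Yu \cite{Yu}. The Subspace Theorem has recently been used to force many nonzero digits in work on Bernoulli convolutions \cite{Bern}. The proof of Lemma \ref{lem:container} is a fingerprint argument as in the container method \cite{BMS}, and our coupling is modeled on the Bassalygo--Elias bound \cite{Bassalygo}. Applying Shmerkin's theorem to a subsystem, as we do at the very end, is an idea of Jordan and Rapaport \cite{JR}.

\section{Diophantine and fractal preliminaries}\label{S:prelim}

In Sections \ref{S:prelim}--\ref{S:intervals} we fix $D,A,p$ as in Theorem \ref{thm:intervals}, a second base $q\in D$, and $k_0\in\N$ with $\Pp(D)\cap[p^{k_0},\infty)\subseteq A$. The letters $c,C$ denote positive constants depending on these data.

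A \emph{power} is a number $a=d^n$ with $d\in D$ and $n\ge0$. Its \emph{level} is $\log_pa$, and $A(I)$ is the set of powers with level in $I$. Put $\tau=1/(100\max D)$. For a \emph{frequency} $\theta\in\T=\mathbb R/\Z$, the \emph{label} of $a$ is the multiple of $2\tau$ nearest to $a\theta$ in $\T$. We call $a$ \emph{active} for $\theta$ if $\|a\theta\|\ge\tau$, and break ties so that the active powers are those with nonzero label. A frequency $\xi$ is \emph{loud} at $a$ if $\|a\xi\|>2\tau$, and it is \emph{quiet} on $I$ if it is loud at no $a\in A(I)$. Thus $\theta-\theta'$ can be loud only where the labels for $\theta$ and $\theta'$ differ.

We shall constantly use that, for $\eps<1/(2d)$,
\begin{equation}\label{eq:quiet}
 \|d^ix\|\le\eps\ \text{ for }0\le i\le n\quad\Longrightarrow\quad\|x\|\le\eps d^{-n}.
\end{equation}
The \emph{energy} of $\theta$ on an interval $I$ is $E_I(\theta):=\sum_{a\in A(I)}\|a\theta\|$. By \eqref{eq:quiet}, it is comparable to the number of active powers in $A(I)$, up to an additive constant. It changes by $O(1)$ when $\theta$ moves by $O(p^{-\sup I})$. The \emph{leading level} $\ld(\xi)$ of $\xi\ne0$ is the least integer $j\ge0$ with $\|p^j\xi\|\ge1/(2p)$. Then $\xi$ is loud at $p^j$, and $1/(2p)\le p^j\|\xi\|\le1/2$.

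We need the following case of Baker's theorem \cite{Baker}. Let $a,b\in\Z$ and $V\ge1$, and let $\alpha$ be a positive rational with numerator and denominator $O(p^{2V})$. Then
\begin{equation}\label{eq:Baker}
 p^aq^b\alpha=1\quad\text{or}\quad|p^aq^b\alpha-1|\ge\exp\Big(-CV\log\Big(2+\frac{|a|+|b|}V\Big)\Big).
\end{equation}
Call a real number $x$ \emph{$(V,R)$-resonant} if some $\xi\ne0$ with $x-V\le\ld(\xi)\le x$ is quiet on $[x,x+RV)$.

\begin{lem}\label{lem:res}
Let $V\ge1$, and let $R$ exceed a suitable constant.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The distance between two $(V,R)$-resonant numbers is at most $CV$ or at least $e^{cR}V$.
\item If $x$ is $(V,R)$-resonant, then $R\le C\log(2+x/V)$.
\item An interval of length $e^{cRV}$ contains $O(p^{2V})$ integers that are $(V,R)$-resonant.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi\in[-1/2,1/2]$ witness that $x$ is resonant, and let $p^a,q^b$ be the least powers of $p,q$ of level at least $x$. By \eqref{eq:quiet}, $p^a\xi$ and $q^b\xi$ are within $O(p^{-RV})$ of integers $P$ and $Q$. These are nonzero, of the same sign, and $O(p^V)$. Hence
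\[
 p^aq^{-b}Q/P=1+O(p^{-RV}).
\]
For (i), divide the left-hand sides belonging to $x$ and $x'$. If the quotient is exactly $1$, multiplicative independence gives $|x-x'|\ll V$. Otherwise \eqref{eq:Baker} gives $R\ll\log(2+|x-x'|/V)$. For (iii), two resonant integers with the same pair $(P,Q)$ are more than $e^{cRV}$ apart, by the case $\alpha=V=1$ of \eqref{eq:Baker}.

Part (ii) follows from \eqref{eq:Baker} unless $p^aQ=q^bP$, in which case $x\ll V$. For each $d\in D$, the number $\xi$ is within $O(p^{-x-RV})$ of a fraction whose denominator is a power of $d$ of size $O(p^x)$. If $x\ll V$ and $R$ is large, these fractions coincide. As $\gcd(D)=1$, they are integers, contrary to $\|\xi\|\gg p^{-x}$.
\end{proof}

Applying (ii) with $V$ running through the powers of $C\log N$, we find that if $j=\ld(\xi)$ and $j+t\le N$, then
\begin{equation}\label{eq:Stewart}
 \#\{a\in A([j,j+t)):\xi\text{ is loud at }a\}\gg\frac{\log t}{\log\log N}.
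\end{equation}
Most leading levels force much more energy than this. Let $\Xx(W,\delta)$ be the set of $j$ for which some $\xi$ with $\ld(\xi)=j$ has $E_{[j,j+W)}(\xi)\le\delta W$.

\begin{lem}\label{lem:generic}
For every $\eps>0$ there is $\delta>0$ such that, for large $W$, every interval of length $T=e^{cW}$ contains at most $T^\eps$ elements of $\Xx(W,\delta)$.
\end{lem}

\begin{proof}
Let $q^b$ be the least power of $q$ of level at least $j$. By \eqref{eq:quiet}, the labels on $[j,j+W)$, together with the bounded integer parts, determine $p^j\xi$ and $q^b\xi$ to within $O(p^{-W})$. So they determine $p^j/q^b$ to the same accuracy. If $\delta$ is small, there are at most $T^\eps$ possible sets of such data. By \eqref{eq:Baker}, two levels with the same data are more than $T$ apart.
\end{proof}

\begin{lem}\label{lem:subspace}
For every $k\in\N$ there is $K\ll k^2$ such that the following holds for every $H$ and all $W\ge W_0(k,H)$. Let $\xi,\xi'$ have leading levels $j,j'$ with $|j-j'|\le HW$. Suppose that the levels in $[j,j+KW)$ at which $\xi$ is loud can be covered by $k$ intervals of length $W$, and likewise for $\xi'$ and $j'$. Then $|j-j'|\le KW$.
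\end{lem}

\begin{proof}
Let $[x]$ denote the largest divisor of $x$ coprime to $pq$. Evertse's theorem \cite[Corollary 1]{Evertse} implies that if $x_0,\dots,x_n$ are integers with greatest common divisor $1$, with sum zero, and with no vanishing proper subsum, then
\begin{equation}\label{eq:Evertse}
 (\max|x_i|)^{1-\eps}\ll_{n,\eps}[x_0]\cdots[x_n].
\end{equation}
Let $q^b,q^{b'}$ be the least powers of $q$ of levels at least $j,j'$, and take $\xi,\xi'\in[-1/2,1/2]$. Expand $p^j\xi$ in base $p$, always rounding to the nearest integer, and group the nonzero digits according to the $k$ intervals. Up to an error $O(p^{-KW})$, this writes $p^j\xi$ as a sum of at most $k+1$ terms $up^{-\alpha}$ of size $O(1)$, with integers $u\ll p^W$ and $0\le\alpha\ll KW$. Do the same for $q^b\xi$, $p^{j'}\xi'$, and $q^{b'}\xi'$, and multiply out the identity
\[
 (p^j\xi)(q^{b'}\xi')=\rho\,(q^b\xi)(p^{j'}\xi'),\qquad\rho=p^{j-j'}q^{b'-b}\asymp1 .
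\]
We obtain a vanishing sum in $\Z[1/pq]$. It consists of at most $n=2(k+1)^2$ left and right terms, and one error term $x_0\ll p^{-KW}$. Split it into minimal vanishing subsums, and apply \eqref{eq:Evertse} to each after rescaling, with $\eps$ small in terms of $k$ and $H$.

In the subsum containing $x_0$, every term is then at most $p^{4nW}|x_0|$, which is negligible if $K\ge5n$. In every other subsum, the ratio of any two terms has logarithmic height $O(nW)$. The left terms have a sum of size $\asymp1$. So some subsum of the second kind contains a left term and a right term of size $\gg n^{-2}$. In such terms the exponents $\alpha$ are $O(W)$. Hence $\rho$ has logarithmic height $O(nW)$, and $|j-j'|\ll nW$.
\end{proof}

For a probability measure $\nu$, put $\Qq(\nu,t):=\sup_x\nu([x,x+t])$. If $t\le t'$ and $\nu$ is supported in an interval of length $O(t')$, then
\begin{equation}\label{eq:submult}
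 \Qq(\nu*\nu',t)\ll\Qq(\nu,t)\,\Qq(\nu',t').
\end{equation}
Our last preliminary is a version of Shmerkin's theorem that is uniform over all choices of digit sets.

\begin{lem}\label{lem:Frostman}
Fix $\ell\in\N$. For each $j\ge1$, let $\Ff_j$ be a nonempty family of subsets of $A([j\ell,(j+1)\ell))$, and let $\nu_j$ be the law of the sum of a uniformly random member of $\Ff_j$. Then as $n\to\infty$, uniformly in $i$ and in the families,
\[
 \Qq(\nu_i*\dots*\nu_{i+n-1},p^{i\ell})\le e^{o(n)}\prod_{j=i}^{i+n-1}\max\{|\Ff_j|^{-1},p^{-\ell}\}.
\]
\end{lem}

\begin{proof}
We recall \cite[Theorem 1.11]{Shmerkin}. Let $(Y,S)$ be a uniquely ergodic compact system and let $0<\lambda<1$. Let $y\mapsto\Delta(y)$ be an almost everywhere continuous family of probability measures with boundedly many atoms in a fixed interval. Let $\mu_y$ be the law of $\sum_{j\ge0}\lambda^jZ_j$, where the $Z_j$ are independent with laws $\Delta(S^jy)$. Suppose that every $\mu_y$ is nonatomic, and that for almost every $y$ the formal atoms of $\sum_{j<n}\lambda^jZ_j$ are distinct and $e^{-O(n)}$-separated for infinitely many $n$. Then for $t>1$ the limit defining the $L^t$ dimension of $\mu_y$ exists uniformly in $y$ and equals
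\[
 \min\Big\{1,\ \frac{\int\log\|\Delta\|_t^t}{(t-1)\log\lambda}\Big\}.
\]

Put $\lambda=p^{-\ell}$ and $u(j)=(j\ell\log_dp)_{d\in D}$, and let $G$ be the closure of $\{u(j)\}$ in $\T^D$. For $u\in G$, let $A_u$ be the set of pairs $(d,t)\ne(p,\ell)$ with $t\equiv-u_d\pmod1$ and $1\le d^t\le p^\ell$. When $u=u(j)$ with $j\ge1$, the numbers $p^{j\ell}d^t$ form $A([j\ell,(j+1)\ell))$. The sequences $(u,(\Ff_j)_{j\in\Z})$, where $\Ff_j$ is a nonempty family of subsets of $A_{u-u(j)}$, form a compact system under the shift. Let $\Delta$ be the law of $\sum d^t$ over a random member of $\Ff_0$, and put
\[
 F_n=\log\Qq\Big(\text{law of }\sum_{j<n}\lambda^jZ_j,\ \lambda^n\Big)-\sum_{0\le j<n}\log\max\{|\Ff_j|^{-1},\lambda\}.
\]
These functions are upper semicontinuous, and by \eqref{eq:submult} they are subadditive up to a constant. By the subadditive variational principle \cite[Theorem A.3]{Morris}, it suffices to show that $\lim F_n/n\le0$ almost everywhere for each ergodic measure.

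Such a measure projects to Haar measure on $G$. By Weiss's relative Jewett--Krieger theorem \cite{Weiss,GW}, it has a uniquely ergodic model with a continuous factor map onto $G$. The family $\Ff_0$ is coded by a function with finitely many values. Altering this function on a set of measure $\eps$ makes it almost everywhere continuous. This changes $\lim F_n/n$ by $O_\ell(\eps)$, since changing one family changes $F_n$ by $O_\ell(1)$. If now $\int\log|\Ff_0|=0$, there is nothing to prove. Otherwise unique ergodicity makes every $\mu_y$ nonatomic, and Shmerkin's theorem with $t\to\infty$ gives the required bound, once separation is checked.

The tangent space of $G$ is spanned by rational vectors, and no coordinate other than the one indexed by $p$ vanishes on it. By multiplicative independence, it contains a vector $v$ for which the numbers $v_d\log d$ are distinct. A difference of two formal atoms is one of $e^{O(n)}$ expressions $\sum_dP_dd^{-u_d}$ with $\max|P_d|\ge e^{-O(n)}$. Along a unit segment in the direction $v$, this is an exponential polynomial with fixed distinct exponents. It is therefore smaller than $\delta\max|P_d|$ only on a set of measure $O(\delta^{1/|D|})$. Separation follows from the Borel--Cantelli lemma.
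\end{proof}

\section{The structure of frequencies of small energy}\label{S:structure}

A \emph{cell of level $m$} is an arc of length $p^{-m-1}$, so differences within it have leading level at least $m$. Throughout this section, $I=[m,m')$ with integers $k_0\le m<m'\le N$, and $\Theta_E$ is the set of $\theta$ in a given cell of level $m$ with $E_I(\theta)\le E$. Only powers in $A(I)$ are considered. Two frequencies are \emph{separated} if their difference has leading level less than $m'$.

A statement holds \emph{for large $E$} if it holds whenever $E/\min\{|I|,\log N\}^{1/2}$ exceeds a constant. This constant may depend on the parameters already chosen, but not on $N$, $I$, or the cell.

We begin by restricting the levels at which elements of $\Theta_E$ can part company.

\begin{lem}\label{lem:tree}
For every $\eps>0$ there is $B$ such that, for large $E$, the set $\Theta_E$ splits into at most $e^{\eps E}$ classes with the following property. For each class there is a set $J$ of at most $BE$ integers which contains $\ld(\theta-\theta')$ for all separated $\theta,\theta'$ in the class.
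\end{lem}

\begin{proof}
We may assume that $N$ is large. Choose large integers $s_0,k,W_0$ in this order, and let $K\ll k^2$ be the constant of Lemma \ref{lem:subspace} for $2k$.

\emph{A forest of intervals.} The roots are the intervals into which $I$ is cut by the points $m'-(4/3)^i$, $i\ge0$. A node $P$ of length $W<W_0$ is a leaf. If $W\ge W_0$, let $w$ be the least number $2^{-i}W\ge W_0/2$, with $i\ge0$, for which some $\xi$ with leading level $j_P\in P$ is quiet on $[j_P+w,j_P+W)$. Cut $P$ at those points $j_P\pm2^sw\in P$, $s\ge s_0$, which are at least $2^sw$ away from its ends. The piece containing $j_P$ is the \emph{core}, and its length is between $w$ and $2^{s_0+2}w$. Each other piece is an \emph{outer child}. It has an index $s\ge s_0$, lies at distance $2^sw$ from $j_P$, and has length between $2^sw$ and $3\cdot2^sw$.

If $w<W_0$, the core is a leaf. Otherwise, call $j$ in the core \emph{cheap} if it is the leading level of some $\xi$ whose loud levels in $[j,j+w/100)$ can be covered by $2k$ intervals of length $w/(100K)$. By Lemma \ref{lem:subspace}, the cheap levels lie within $w/100$ of each other. Cut the core into children of lengths between $w/100$ and $w/8$, so that one of them, the \emph{special child}, contains all the cheap levels. Lengths decrease geometrically along branches, so nodes of comparable length have bounded overlap.

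\emph{Tests.} Given $\theta\in\Theta_E$, let $T$ be the set of levels of its active powers, so that $|T|\ll E$. A node $[x,y)$ \emph{passes} under the following conditions, where $W,w$ belong to its parent.
\begin{enumerate}[label=(\alph*)]
\item A special child passes if $T$ meets $[x+w/2,y+W)$.
\item Another piece of a core passes if $T\cap[x,y+w/100)$ cannot be covered by $k$ intervals of length $w/(100K)$.
\item An outer child of index $s$ passes if $T\cap[x,y+2^{s-1}w)$ cannot be covered by $\lfloor\sqrt s\rfloor$ intervals of length $2^{s/2}w$.
\item A root longer than $\exp((\log N)^{1/3})$ passes if $T$ has at least $(\log N)^{1/4}$ points in $[x,2y-x)$.
\end{enumerate}
The shorter roots and the uncut cores always pass.

If a node fails for both $\theta$ and $\theta'$, then it does not contain the leading level $j$ of $\xi=\theta-\theta'$. For (a) this follows from the minimality of $w$, for (b) from the definition of cheap levels, and for (d) from \eqref{eq:Stewart}. For (c), suppose that the node contains $j$, and let $2^{s/2}w\le v\le2^{3s/4}w$. If $\xi$ were quiet on $[j+v,j+s^2v)$, then $j+v$ and $j_P+v$ would both be $(v,s^2-1)$-resonant, contrary to Lemma \ref{lem:res}(i). So $\gg s/\log s$ intervals are needed to cover the loud levels of $\xi$, and the node passes for $\theta$ or $\theta'$.

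The \emph{tree} of $\theta$ consists of the nodes which pass together with all their ancestors. We classify frequencies by their trees, and let $J$ be the set of integers in the leaves belonging to the tree. By the last paragraph, $J$ contains the required leading levels. It remains to bound the size and the number of the trees.

\emph{Counting.} Choose nested sets $T_i$, $i\in\Z$, with $T_i=T$ for very negative $i$ and with $T_{i+1}$ a maximal $2^{i+1}$-spaced subset of $T_i$. The \emph{rank} of $z\in T$ is $\sup\{2^i:z\in T_i\}$. Every point of $T$ is within $2^{i+1}$ of $T_i$. Hence, if $Y$ is an interval and $T\cap Y$ cannot be covered by $n$ intervals of length $v$, then at least $n$ points within $v$ of $Y$ have rank between $v/8$ and $2|Y|$. We charge nodes to such points.

A passing node of type (b) charges $k$ points, and each point is charged $O(\log K)$ times. So there are $O(E\log k/k)$ such nodes.

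A passing node of type (c) with $S\le s<2S$ charges $\gg\sqrt S$ points. Suppose that a point $z$ of rank $\Delta$ is charged by two such nodes, with parents $P,P'$ and with $V=2^sw\ge100\cdot2^{s'}w'$. Then $V/3\le|z-j_P|\le5V$ and $|z-j_{P'}|\le V/20$, so $|j_P-j_{P'}|\asymp V$. Put $v=8\Delta2^{-S/2}\ge\max\{w,w'\}$. Both $j_P+v$ and $j_{P'}+v$ are $(v,c2^{S/2})$-resonant, while $2^{S/2}\ll V/v\le2^{2S}$. This contradicts Lemma \ref{lem:res}(i). So each point is charged $O(1)$ times, and there are $O(E/\sqrt S)$ such nodes.

If a special child of $P$ and its own special child both pass, then $T$ meets both $[x,x+w/4)$ and $[x+w/2,y+W)$. So $P$ charges a point $z$ of rank $\Delta$, where $w\ll\Delta\ll W$, at distance $O(\Delta)$ from its core. A descendant of $P$ within $O(\Delta)$ of $z$ has length $O(2^{s_0}\Delta)$. Thus the longer nodes charging $z$ are disjoint, and $z$ is charged $O(s_0)$ times. Each of the remaining special children in the tree ends a chain of special children, and such a chain begins at a root or at a node of type (b) or (c). Finally, there are $o(E)$ short roots, and $O(E(\log N)^{-1/4})$ of the $O(\log N)$ long roots pass.

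The tree therefore has $O(s_0E)$ nodes, and $|J|\le BE$. List its nodes in breadth-first order. To specify the tree, it is enough to give the passing roots, the children of types (b) and (c), and the ends of the chains. The logarithm of the number of choices is
\[
 \ll o(E)+E\,\frac{(s_0+\log k)\log k}{k}+\sum_{S=s_0,2s_0,4s_0,\dots}\frac{E\log S}{\sqrt S},
\]
and our choice of parameters makes it less than $\eps E$.
\end{proof}

Separated members of a class are distinguished by the labels of $p^j$, $j\in J$. Hence, for large $E$,
\begin{equation}\label{eq:count}
 \text{a pairwise separated subset of $\Theta_E$ has at most $e^{CE}$ elements.}
\end{equation}
Also, the frequencies not separated from a given $\theta\in\Theta_E$ have only $O(E)$ active powers between them. So there are at most $e^{CE}$ possible sets of active powers.

An \emph{$\eta$-sample} is a set of at most $\eta E$ powers which are all active for one $\theta\in\Theta_E$, called a witness. The next lemma says that a sample carries little information, although there may be far more than $E$ positions available for each of its elements.

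\begin{lem}\label{lem:sample}
For every $\eps>0$ there is $\eta>0$ such that, for large $E$, there are at most $e^{\eps E}$ different $\eta$-samples.
\end{lem}

\begin{proof}
Let $\kappa<\infty$ be the infimum of the $\eps$ for which the statement holds, and suppose that $\kappa>0$. Let $B_0$ be the constant of Lemma \ref{lem:tree} for $\kappa/4$. Choose a small $c_0>0$ such that a set of $B_0E$ powers has at most $e^{\kappa E/4}$ labelings with at most $c_0E$ nonzero labels. Let $\eps$ be small in terms of $\kappa$ and $c_0$. There is a sequence of instances, with $\eta\to0$ and $E/\min\{|I|,\log N\}^{1/2}\to\infty$, having more than $e^{(\kappa-\eps)E}$ samples.

Apply Lemma \ref{lem:tree} with $\kappa/4$ and with $\eps$, obtaining sets $J_0$ and $J$ for each frequency, where $|J|\le BE$. Consider the frequencies for which at most $c_0E$ of the powers $p^j$, $j\in J$, are active. Separated ones are distinguished by their two classes and their labels on $J\cap J_0$. So these frequencies witness at most $e^{(\kappa/2+\eps+o(1))E}$ samples. Consequently, there are one set $J$ and at least $e^{(\kappa-3\eps)E}$ samples having witnesses $\theta$ with $\sum_{j\in J}\|p^j\theta\|\ge c_0\tau E$.

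Fix $k\ge2B/(c_0\tau)$. Choose $S_1,\dots,S_k$ independently and uniformly among these samples, with witnesses $\theta_1,\dots,\theta_k$. The sum $\Sigma=\theta_1+\dots+\theta_k$ lies in one of $k$ cells. Its energy on the powers $p^j$, $j\in J$, is at most $|J|$, so
\[
 E_I(\Sigma)\le k(1-c_0\tau)E+BE\le k(1-c_0\tau/2)E=:E'.
\]
We show that $\Sigma$ nevertheless retains almost all the information in the $S_l$.

Call a power $a$ \emph{popular} if $\E\|a\theta_1\|\ge\eps\tau/(2k)$, or if it is the last power of its base in $A(I)$. There are $O_{\eps,k}(E)$ popular powers. An element $a\in S_l$ is \emph{hidden} if it is not popular and $\|a\Sigma\|<\tau/2$. Given $S_l$, each element is hidden with probability at most $\eps$, by Markov's inequality. If $a=d^n\in S_l$ is neither popular nor hidden, then $a$ or $da$ is active for $\Sigma$. Collect one such active power for each of these elements into a set $S'$. It is a $2\eta$-sample for the energy $E'$, so its Shannon entropy satisfies $H(S')\le(\kappa+\eps)E'+\log k$.

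Write $S_l=\{a_1<a_2<\cdots\}$. Given $S'$, there are $e^{o(E)}$ possibilities for the size of $S_l$, the indices of its hidden elements, and the values of its other elements. Encode each hidden $a_i$ using its conditional law given $|S_l|,a_1,\dots,a_{i-1}$. The expected cost is at most $\eps H(S_l)$. Hence $H(S_l\mid S')\le\eps H(S_l)+o(E)$, and by independence
\[
 H(S')\ge\sum_l\big(H(S_l)-H(S_l\mid S')\big)\ge k(1-\eps)(\kappa-3\eps)E-o(E).
\]
For small $\eps$ this contradicts the upper bound.
\end{proof}

\begin{lem}\label{lem:container}
For every $\eps>0$ there is $B$ such that, for large $E$, the set $\Theta_E$ splits into at most $e^{\eps E}$ classes, in each of which all active powers belong to one set of size at most $BE$.
\end{lem}

\begin{proof}
Let $\Ff$ be the family of sets of active powers, and let $f(S)$ be the proportion of its members containing $S$. Fix a small $\rho>0$. To $T\in\Ff$ assign a maximal $S\subseteq T$ with $f(S)\le\rho^{|S|}$. As $|\Ff|\le e^{CE}$, we have $|S|\le CE/\log(1/\rho)$, so at most $e^{\eps E}$ sets $S$ occur by Lemma \ref{lem:sample}. Every $a\in T\setminus S$ satisfies $f(S\cup\{a\})>\rho f(S)$, and only $O(E/\rho)$ powers have this property.
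\end{proof}

Next we show that almost no freedom comes from regions where the energy is thinly spread.

\begin{lem}\label{lem:thin}
For every $\eps>0$ there is $\delta>0$ such that the following holds for every large integer $W$ and for large $E$. Let $Z\subseteq\Z$, and let $\Theta\subseteq\Theta_E$ be pairwise separated. Suppose that $E_{[j,j+W)}(\theta)\le\delta W$ for all $\theta\in\Theta$ and all integers $j\notin Z$ with $[j,j+W)\subseteq I$. Then $|\Theta|\le\tau^{-|Z|}e^{\eps E}$.
\end{lem}

\begin{proof}
We prove the bound with $O(\eps)$ in place of $\eps$. We may assume that $\Theta$ lies in one class of Lemma \ref{lem:tree}. Leading levels of differences then lie in $Z$, or within $W$ of $m'$, or in $Y=J\cap\Xx(W,2\delta)$.

Let $\ell_0$ be large, and put $\ell_{i+1}=\ell_i^3$ for $i\ge0$, $\ell_{-1}=1$, and $\Gamma=2^{\ell_1+1}$. Write $n_j(V)=|Y\cap[j-V,j+V]|$. By Lemma \ref{lem:generic}, $n_j(T)\le2T^{\eps'}$, where $\eps'$ is as small as we please. So for each $j\in Y$, the inequality $n_j(\Gamma V)<2n_j(V)$ holds for all but a proportion $O(\eps'\log\Gamma)$ of the numbers $V=\Gamma^t\le T/\Gamma$. Fix $V$ for which it holds for all but $\eps E$ elements of $Y$, and call these elements \emph{regular}. Two regular elements cannot have $2V<|j-j'|\le(\Gamma-1)V$, since $n_j(V)+n_{j'}(V)$ would be less than both $2n_j(V)$ and $2n_{j'}(V)$.

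For regular $j$ consider the intervals
\[
 G_i(j,s)=[j+2^{s\ell_i}V,\ j+2^{(s+1)\ell_i}V),\qquad1\le s<\ell_i^2 .
\]
Let $i(j)$ be the least $i\ge0$ such that no $\xi$ with leading level $j$ is quiet on any of them. By Lemma \ref{lem:res}(ii), $\ell_{i(j)}\le\max\{\ell_0,C(\log\log N)^3\}$.

We claim that, in any interval of length $2^{\ell_{i+1}}V$, the regular $j$ with $i(j)\ge i$ can be covered by $\ell_{i-1}^2$ intervals of length $2^{\ell_i}V$. For $i=0$ this was shown above. For $i\ge1$ and $\ell=\ell_{i-1}$, each such $j$ has an $s<\ell^2$ for which $j+2^{s\ell}V$ is $(2^{s\ell}V,2^\ell-1)$-resonant. Since $\exp(c2^\ell)>2^{\ell^9}$, Lemma \ref{lem:res}(i) shows that the $j$ with the same $s$ lie within $C2^{s\ell}V\le2^{\ell_i}V$ of each other. This proves the claim.

By iteration, an interval of length $2^{\ell_{i+1}}V$ contains at most $3V\ell_i$ regular $j$ with $i(j)\ge i$. So the number of regular $j$ with $j+2^{\ell_{i(j)+1}}V>m'$ is
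\[
 \ll V\big(\ell_0+\min\{\log|I|,(\log\log N)^3\}\big)=o(E),
\]
and we discard them. Choose $s_i\in[1,\ell_i^2)$ uniformly at random, and let $G$ be the union of the intervals $G_{i(j)}(j,s_{i(j)})$ over the remaining regular $j$. By the claim, a given level lies in $G$ with probability $\ll\sum_i\ell_{i-1}^2/\ell_i^2\ll\ell_0^{-2}$. So for some $G$, half of the elements of $\Theta$ have $O(E/\ell_0^2)$ active powers in $G$. By Lemma \ref{lem:sample}, these elements have at most $e^{\eps E}$ labelings on $G$.

Two elements whose difference has a remaining regular leading level have different labels on $G$. The other possible leading levels $j$ number at most $|Z|+2\eps E$, and they are detected by the labels of $p^j$. The lemma follows.
\end{proof}

Lemma \ref{lem:thin} leaves open the possibility that the thinly spread digits vary as a function of the dense ones. The next lemma excludes this.

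\begin{lem}\label{lem:dust}
For every $\eps>0$ there is $R\in\N$ with the following property. One can choose $\delta_1,L_1,\dots,\delta_R,L_R$ in this order, where $\delta_i>0$ and $L_i$ is any sufficiently large integer, so that the following holds for large $E$. Let $Y\subseteq A(I)$ and $\Theta\subseteq\Theta_E$. Suppose that, for each $i$ and each $\theta\in\Theta$, every interval of length $L_i$ contains the levels of at most $\delta_iL_i$ active elements of $Y$. Then $\Theta$ splits into at most $e^{\eps E}$ classes, within each of which $\|a(\theta-\theta')\|\le20\tau$ for all $a\in Y$.
\end{lem}

\begin{proof}
Again we allow $O(\eps)$ in place of $\eps$. We may assume that $Y$ consists of powers of one base $d$. By Lemma \ref{lem:container}, we may also assume that all active powers, and $Y$ itself, lie in a set $Z^*$ with $|Z^*|\le BE$, where $B\ge1$.

Put $R=\lceil B/\eps\rceil$ and $\alpha_1=1$. Given $\alpha_i$, put $k_i=\lceil B/(\eps\alpha_i)\rceil$ and $\beta_i=\eps/(Bk_i^2)$. Take $\delta_i$ small in terms of $\eps,B,\beta_i$, and let $L_i\ge k_i$. Let $\delta_i'$ be given by Lemma \ref{lem:thin} for the parameter $1/(k_iL_i)$, and take $\alpha_{i+1}<\alpha_i$ much smaller than $\delta_i'/(k_iL_i)$. Finally, let $W$ be very large, and cut $I$ into blocks of length $W$. There is an $i\le R$ such that the \emph{middle} blocks, those containing more than $\alpha_{i+1}W$ and at most $\alpha_iW$ elements of $Z^*$, contain at most $\eps E$ elements in all. Write $k,\beta,L$ for $k_i,\beta_i,L_i$.

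Call $y\in Y$ \emph{crowded} if $Z^*$ contains more than $\beta L$ of the numbers $yd^t$, $|t|\le2L$. The crowded elements are covered by $O(BE/(\beta L))$ intervals of length $L$, so $O(\delta_iBE/\beta)$ of them are active for any one $\theta$. At a cost of $e^{O(\eps E)}$ classes, we fix the labels of the crowded elements, of the powers within $2L$ steps of the ends of $I$, and of the powers in middle blocks. We remove all of these from $Y$.

Let $\Theta'$ be a maximal subset of one class such that any two of its members satisfy $\|y(\theta-\theta')\|>10\tau$ for some $y\in Y$. It suffices to prove that $|\Theta'|\le e^{O(\eps E)}$.

For integers $0\le s_1,\dots,s_k<L$, let $Y_l$ be the set of $y\in Y$ such that $yd^{s_{l'}-s_l+t}\in Z^*$ for some $l'\ne l$ and $0\le t\le k$. A random choice gives $\sum|Y_l|\le k^3\beta BE=\eps kE$. Choose $\Theta_l\subseteq\Theta'$ with constant labels on $Y_l$ and $|\Theta_l|\ge\tau^{|Y_l|}|\Theta'|$. Fix $\theta_0\in\Theta'$, and consider the frequencies
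\[
 \Sigma=\sum_{l=1}^kd^{s_l}(\theta_l-\theta_0),\qquad\theta_l\in\Theta_l .
\]
If $\theta_l\ne\theta_l'$, pick $y\in Y\setminus Y_l$ with $\|y(\theta_l-\theta_l')\|>10\tau$. By \eqref{eq:quiet}, each other summand contributes at most $2\tau d^{-k}$ to $\|yd^{-s_l}(\Sigma-\Sigma')\|$. So distinct tuples give frequencies at least $8\tau p^{-m'}$ apart. A proportion of them, bounded below independently of $E$, forms a pairwise separated subset of one cell.

The frequency $\theta_l-\theta_0$ is loud only at elements of $Z^*$ outside the middle blocks. By \eqref{eq:quiet}, an interval containing $n$ such elements carries energy $O(kL(n+1))$ for $\Sigma$. Hence $E_I(\Sigma)\ll kLE$. Moreover, $E_{[j,j+W)}(\Sigma)\le\delta_i'W$ unless $[j,j+W)$ meets a block with more than $\alpha_iW$ elements of $Z^*$. There are at most $2BE/\alpha_i\le2\eps kE$ such $j$. Lemma \ref{lem:thin} gives $\prod|\Theta_l|\le e^{O(\eps kE)}$, and so $|\Theta'|\le e^{O(\eps E)}$.
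\end{proof}

We can now prove the main result of this section. The preceding bounds extend at once to a bounded number of cells, and from now on we let $\Theta_E$ lie in an arc of length $10p^{-m}$.

Let $\omega$ be a random variable with a smooth density supported in $[1/3,2/3]$, and let $\psi(x)$ be the probability that $\lfloor x+\omega\rfloor=0$. Then $\psi$ is smooth, is supported in $[-2/3,2/3]$, equals $1$ on $[-1/3,1/3]$, and satisfies $\sum_n\psi(x-n)=1$. For $f\in\ell^1(\Z)$ put $\widehat f(\theta)=\sum f(n)e^{2\pi in\theta}$.

Let $I'\subseteq I$ be an interval with integer endpoints, and let $Z$ be a family of disjoint subintervals, called \emph{zones}. The components of their complement in $I'$ are the \emph{gaps}. Let $U_Z$ be the law of $\sum v_aa$, where $a=d^n$ runs over the powers in the gaps, and the $v_a$ are independent and uniform on $\{0,\dots,d-1\}$.

\begin{prop}\label{prop:multiplier}
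Let $\eps>0$, and let $\Phi\ge1$ be nondecreasing with $\Phi(L)=o(L)$. For large $E$ there is $\chi\in\ell^1(\Z)$ such that $\widehat\chi=1$ on $\Theta_E$ and
\[
 |\chi|\le\sum_Z\pi_Z*U_Z*U_Z*U_Z .
\]
Here the $\pi_Z$ are nonnegative, $\sum_Z\|\pi_Z\|_1\le e^{\eps E}$, and each $Z$ is a family of zones in $I'$ with $\sum_{b\in Z}\Phi(|b|)\le\eps E$.
\end{prop}

\begin{proof}
We allow $O(\eps)$ in place of $\eps$. Let the $\omega_a$ be independent copies of $\omega$. For a power $a$ of $d$, put $n_a=\lfloor a\theta+\omega_a\rfloor$, and define the random digit $v_a=n_{da}-dn_a$. The digits are bounded, and $v_a\ne0$ only if $a$ is active. Conversely, if $a$ is active, then $v_{d^sa}\ne0$ for some $0\le s\le C$. Let $\mathcal V$ be the set of words $(v_a)_{a\in A(I')}$ that can occur for some $\theta\in\Theta_E$.

Take the parameters of Lemma \ref{lem:dust}, and put $t_i=\lfloor c\delta_iL_i\rfloor$. We may arrange that $L_i\mid L_{i+1}$ and $\Phi(L_i)\le\eta t_i$, where $\eta$ is small in terms of $\eps$ and $R$. Cut $I'$ into nested blocks, those of type $i$ having length $L_i$, except for a shorter last one. Given a word, the \emph{weight} of a block of type $i$ is the minimum of $t_i$ and the sum of the weights of its children. For $i=1$ this sum is replaced by the number of nonzero digits. The block is \emph{full} if its weight is $t_i$. The \emph{pattern} of a word consists of its maximal full blocks and its digits outside them. A word has a given pattern exactly when it has these digits and these blocks are full.

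Start with the sum of the indicators of the patterns occurring in $\mathcal V$. In each term, replace each condition that a block $b$ be full by using
\[
 \mathbf 1[b\text{ is full}]=1-\sum\mathbf 1[\text{the word has a given pattern on }b],
\]
the sum being over the patterns on $b$ for which $b$ is not full. Multiply out, and discard the terms which vanish on $\mathcal V$. A block for which the summand $1$ was chosen becomes a zone. After $R$ such rounds we have a signed sum, equal to $1$ on $\mathcal V$, in which each term prescribes the digits outside a family $Z$ of zones and nothing else.

The \emph{history} of a term is the record of the blocks required to be full, and of those turned into zones, in each round. The history and the prescribed digits determine the term. In each round, the blocks required to be full are disjoint full blocks of one word in $\mathcal V$. Their weights therefore sum to $O(E)$. So there are $O(\eta E)$ of them, and they are specified by their types and by a sample containing one active power from each. By Lemma \ref{lem:sample} there are at most $e^{\eps E}$ histories. Also $\sum_{b\in Z}\Phi(|b|)\ll R\eta E$.

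Give zones their full weight. A round of expansion does not increase the weight of any block, so a term prescribes fewer than $t_i$ nonzero digits in each block of type $i$.

Fix a history. Consider a gap and a base $d$ whose powers in the gap are $a,da,\dots,d^{n-1}a$. The digits prescribe the integers $c_i=n_{d^ia}-d^in_a$ for $0\le i\le n$. Call $c_n$ the \emph{total}. It satisfies $c_n\ll d^n$ and $a\theta\equiv c_nd^{-n}+O(d^{-n})\pmod 1$. Apply Lemma \ref{lem:dust} to frequencies in $\Theta_E$ for which the terms can occur, with $Y$ the set of powers in the gaps, apart from the last $O(1)$ in each gap. By \eqref{eq:quiet}, each class allows $O(1)$ values of each total. So there are $e^{O(\eps E)}$ possible lists of totals.

Define $\widehat\chi(\theta)$ as the expectation of the signed sum, so that $\widehat\chi=1$ on $\Theta_E$. Each zone contains a power of every base. Hence the expectation of a term is a product, over gaps and bases, of the functions
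\[
 \sum_{u\in\Z}F\big(d^n(a\theta-u)-c_n\big),\qquad F(y)=\prod_{i=0}^n\psi\big(d^{i-n}(y+c_n)-c_i\big).
\]
Here $F$ is supported in $[-1,1]$. On that interval, the $C^2$ norms of the $i$-th factor sum over $c_i$ to $1+O(d^{i-n})$. So for a fixed total, the $C^2$ norms of all possible $F$ sum to $O(1)$. The Fourier coefficients of our functions lie on $a\Z$, and their absolute values at $ta$ sum to $O(d^{-n}(1+|t|/d^n)^{-2})$. This sequence is dominated by a measure of mass $O(1)$ convolved with three copies of the uniform measure on $\{0,a,\dots,(d^n-1)a\}$. Convolving over the $O(\eps E)$ gaps and bases, and summing over totals and histories, completes the proof.
\end{proof}

\section{A pointwise estimate}\label{S:pointwise}

For a finite set $X$ of powers, let $\mu_X$ be the law of the sum of a uniformly random subset of $X$, and write $\mu_I=\mu_{A(I)}$. Fix an integer $M\le N$, and put $\mu=\mu_{[k_0,M)}$. For $f\in\ell^1(\Z)$ define
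\[
 \|\widehat f\|_*:=\|f\|_\infty/\|\mu\|_\infty .
\]
Since $\mu_{[k_0,n)}$ is supported in an interval of length $O(p^n)$, we have
\begin{equation}\label{eq:top}
 \Qq(\mu_{[n,M)},p^n)\ll p^n\|\mu\|_\infty .
\end{equation}
The \emph{bumps of level $m$} are the periodizations of the functions $\psi(p^m\theta-u)$, where $u\in\Z/p^m\Z$. They form a partition of unity on $\T$, and each is the Fourier transform of a function of bounded $\ell^1$ norm. The energy of a bump is the energy of its center $u/p^m$.

\begin{prop}\label{prop:stage}
There are $c_1>0$ and $r\in\N$ such that the following holds for every $\Gamma\ge1$. Let $k_0\le m<n_0<\dots<n_r\le M$ be integers such that
\begin{equation}\label{eq:generating}
 \text{for }0\le l<r,\text{ no }\xi\text{ with }m\le\ld(\xi)\le n_l\text{ is quiet on }[n_l,n_{l+1}).
\end{equation}
Let $E$ be large with respect to $I=[m,n_r)$. Let $\beta$ be a bump of level $m$, and let $\varphi$ be a sum of distinct bumps of level $n_0$ whose energies on $[m,n_0)$ lie in $[E,2E)$. Then there is $\chi$ with $\|\chi\|_1\le e^E$ such that $\widehat\chi(\theta)=1$ whenever $\beta(\theta)\ne0$ and $E_I(\theta)\le\Gamma E$, and
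\[
 \|\beta\varphi\,\widehat\chi\,\widehat\mu_{[m,M)}\|_*\le e^{-c_1E}.
\]
\end{prop}

\begin{proof}
Let $A_0$ and $A_1$ consist of the powers whose exponents are congruent to $0$ and $1$ modulo $1000$, and let $A_2$ consist of the rest. There is $\lambda>0$ such that for every interval $Y$,
\begin{equation}\label{eq:decay}
 |\widehat\mu_{A_i\cap A(Y)}(\theta)|\ll e^{-\lambda E_Y(\theta)}\qquad(i=0,1).
\end{equation}
Indeed, all but $O(1)$ active powers in $A(Y)$ have the form $d^sa$ with $a\in A_i\cap A(Y)$ and $0\le s<1000$, and then $\|a\theta\|\ge\tau d^{-1000}$. The same bound holds for the factor of $\widehat U_Z$ belonging to a gap $Y$.

The \emph{strips} of a zone of length $L$ are the intervals $[j\ell,(j+1)\ell)$ contained in it, where $\ell=\ell(L)$ is large and tends to infinity slowly with $L$. By \eqref{eq:Lambda}, the number $n$ of powers from $A_2$ in a strip satisfies
\begin{equation}\label{eq:strip}
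 p^\ell\le e^{n/2.14}<e^{0.4673n}.
\end{equation}
Choose $\Phi(L)=o(L)$ so that $e^{\Phi(L)}$ absorbs the following losses in a zone: the factor $e^{o(L/\ell)}$ from Lemma \ref{lem:Frostman}, a factor $Cp^{2\ell}$ for its ends, and a factor $C\ell^2$ for each strip. Let $\eps$ be small in terms of $\lambda$. Take $\chi$ from Proposition \ref{prop:multiplier} with $I'=[n_0,n_r)$, energy $\Gamma E$, and parameter $\eps/\Gamma$. We may omit from $\varphi$ the bumps whose supports miss that of $\beta$.

\emph{Step 1: the levels below $n_0$.} Define $g$ by $\widehat g=\varphi\,\widehat\mu_{A([m,n_0))\setminus A_1}$. Let $\chi'$ be given by Proposition \ref{prop:multiplier} for $I=I'=[m,n_0)$ and energy $3E$. Let $\beta'$ be a sum of $O(1)$ bumps of level $m$, equal to $1$ on the support of $\varphi$, and put $\widehat h=\beta'\widehat\chi'\widehat\mu_{A_2\cap A([m,n_0))}$. Then $\|h\|_1\ll e^{\eps E}$. Using Lemma \ref{lem:Frostman} in the zones, the uniform base-$p$ digits in the gaps, and \eqref{eq:submult}, we also get $\|h\|_\infty\le e^{O(\eps E)}p^{-n_0}$. By \eqref{eq:decay},
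\[
 \|g\|_2^2\ll e^{-2\lambda E}\|h\|_2^2\le e^{-2\lambda E+O(\eps E)}p^{-n_0}.
\]
By \eqref{eq:count}, $\varphi$ consists of at most $e^{CE}$ bumps. So $|g(x)|\ll_Be^{CE}p^{-n_0}(1+|x|/p^{n_0})^{-B}$ for every $B$. Cut $\Z$ into intervals $\Ii$ of length $p^{n_0}$. Using the first bound for $|x|\le e^{\lambda E/4}p^{n_0}$ and the second beyond, we obtain
\begin{equation}\label{eq:lower}
 \sum_{\Ii}\|g\mathbf 1_{\Ii}\|_2\le e^{-\lambda E/2}p^{-n_0/2}.
\end{equation}

\emph{Step 2: reduction to a collision bound.} Let $Z$ be one of the families of zones for $\chi$. Let $X_0$ be the set of powers from $A_0$ in the zones, and $X_2$ the set of powers from $A_2$ in the strips. Put
\[
 \nu=\mu_{X_2}*\mu_{X_0}*U_Z*U_Z*U_Z .
\]
Let $\kappa$ be the convolution of $\mu_{A_1\cap A([m,n_0))}$ with a nonnegative kernel of mass $O(1)$ which is at least $p^{-m}$ on $[0,p^m)$ and has Fourier support in $\|\theta\|\le p^{-m}$. A Fej\'er kernel will do. We shall prove that, for every interval $\Ii'$ of length $O(p^{n_0})$,
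\begin{equation}\label{eq:collision}
 \|\kappa*(\nu\mathbf 1_{\Ii'})\|_2^2\le e^{O(\eps E)}p^{n_0-2n_r}.
\end{equation}
This suffices. Indeed, the inverse transform of $\beta$ is dominated by a measure of mass $O(1)$ convolved with the uniform measure $u$ on $[0,p^m)$. The function
\[
 |g\mathbf 1_{\Ii}|*u*\mu_{A_1\cap A([m,n_0))}*\nu
\]
is supported in an interval of length $O(p^{n_r})$, and its value at any point involves only the restriction of $\nu$ to one interval $\Ii'$. By Cauchy--Schwarz and \eqref{eq:collision}, it is at most $\|g\mathbf 1_{\Ii}\|_2\,e^{O(\eps E)}p^{n_0/2-n_r}$. Convolve with $\mu_{[n_r,M)}$ and use \eqref{eq:top}. The unused factors of $\mu_{[n_0,n_r)}$ are probability measures and do not increase the supremum. Summing over $\Ii$ and $Z$ and using \eqref{eq:lower} gives the proposition with $c_1=\lambda/4$.

\emph{Step 3: the coupling.} In each strip, containing $n$ elements of $X_2$, choose a uniformly random subset $\zeta$ and two uniformly random subsets $T,T'$ of size $k=\lceil0.18n\rceil$, all independently. Let $Y$ and $Y'$ be the sums, over all strips, of the elements of $\zeta\triangle T$ and of $\zeta\triangle T'$. Let $V$ have law $U_Z$, and let $W,W'$ have law $\mu_{X_0}*U_Z*U_Z$, again independently. Then $X=Y+V+W$ and $X'=Y'+V+W'$ have law $\nu$. They are independent and identically distributed given $V$ and the sets $\zeta$. By convexity, with $\tilde\kappa(x)=\kappa(-x)$,
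\begin{equation}\label{eq:Jensen}
 \|\kappa*(\nu\mathbf 1_{\Ii'})\|_2^2\le\E\big[\mathbf 1_{\Ii'}(X)\,(\kappa*\tilde\kappa)(X-X')\big].
\end{equation}
Condition on $W,W'$, on all $T,T'$, and on the sets $\zeta\cap(T\triangle T')$. This fixes $X-X'$. If $|T\triangle T'|=2s$ in a strip, the other $n-2s$ elements still enter $Y$ independently with probability $1/2$. By Lemma \ref{lem:Frostman} in the zones, the base-$p$ digits of $V$ in the gaps, and \eqref{eq:submult}, the conditional probability that $X\in\Ii'$ is at most
\[
 e^{O(\eps E)}p^{n_0-n_r}\prod_{\text{strips}}f(s),\qquad f(s)=\max\{1,p^\ell2^{2s-n}\}.
\]

We now remove the factors $f(s)$. Let $w_k$ be the law of the contribution of one strip to $Y-Y'$, and let
\[
 P_k(s)=\binom ks\binom{n-k}s\Big/\binom nk
\]
be the law of $s$. Given $s$, the contribution is a randomly signed sum over a random set of size $2s$, and its law does not depend on $k$. We have $\binom nk\ge e^{0.471n}\ge p^\ell$. Also $17^{0.18}(5/4)^{0.82}=e^{0.6929\ldots}<2$. Hence, for large $n$,
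\[
 P_k(s)\,p^\ell2^{2s-n}\le2^{-n}\binom ks16^s\binom{n-k}s4^{-s}\le2^{-n}17^k(5/4)^{n-k}\le1 .
\]
If $s\le k$ and $f(s)>1$, then $s>0.16n$ by \eqref{eq:strip}. So there is $k'\in[k,n/2]$ with $k'(n-k')/n=s+O(1)$, and then $P_{k'}(s)\gg1/n$. It follows that weighting $w_k$ by $f(s)$ produces a measure at most $Cn^2\overline w$, where $\overline w$ is the average of the $w_{k'}$ with $k\le k'\le n/2$. Let $\Omega$ be the convolution of the measures $\overline w$ over all strips. By \eqref{eq:Jensen},
\begin{equation}\label{eq:integral}
 \|\kappa*(\nu\mathbf 1_{\Ii'})\|_2^2\le e^{O(\eps E)}p^{n_0-n_r}\int_\T|\widehat\kappa|^2|\widehat\mu_{X_0}|^2|\widehat U_Z|^4\,\widehat\Omega\,d\theta .
\end{equation}

\emph{Step 4: the integral.} By \eqref{eq:decay}, the function $|\widehat\kappa\,\widehat\mu_{X_0}\widehat U_Z|^2$ is at most $e^{O(\eps E)-2\lambda E_I(\theta)}$, and it is supported in $\|\theta\|\le p^{-m}$.

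Each $w_{k'}$ is the law of a difference of two conditionally independent copies, so $0\le\widehat w_{k'}\le1$. It is also a mixture of translates of measures as in Lemma \ref{lem:Frostman}, with families of size $\binom n{k'}\ge p^\ell$. To integrate $|\widehat U_Z|^2\widehat\Omega$ over a cell of level $n_l$, drop the factors involving levels below $n_l$, and majorize the cell by $O(1)$ bumps. Lemma \ref{lem:Frostman} and \eqref{eq:submult} then bound this integral by $e^{O(\eps E)}p^{-n_l}\cdot p^{n_l-n_r}$.

Sort the frequencies according to the $l\in[1,r]$ for which $E_{[n_{l-1},n_l)}(\theta)$ is least. The integral in \eqref{eq:integral} is at most
\[
 e^{O(\eps E)}p^{-n_r}\sum_{l=1}^r\sum_\theta\exp\big(-\lambda E_{[m,n_l)}(\theta)-\lambda rE_{[n_{l-1},n_l)}(\theta)\big),
\]
where $\theta$ runs over the centers of the cells of level $n_l$ in a tiling of $\|\theta\|\le p^{-m}$. These centers form $O(1)$ pairwise separated subsets of cells of level $m$. By \eqref{eq:count}, those with $E_{[m,n_l)}(\theta)\le\eps E$ contribute $e^{O(\eps E)}$.

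Now consider those with $F-1<E_{[m,n_l)}(\theta)\le F$, where $F\ge\eps E$ is an integer. By \eqref{eq:generating}, separated frequencies have different labels on $[n_{l-1},n_l)$. So by Lemma \ref{lem:sample}, there is $\eta>0$, depending only on $D$, such that at most $e^{\lambda F/2}$ of the centers have $E_{[n_{l-1},n_l)}(\theta)\le\eta F$. The others number at most $e^{CF}$ and carry an extra factor $e^{-\lambda r\eta F}$. If $r\ge C/(\lambda\eta)$, the sum over $F$ is $O(1)$. This proves \eqref{eq:collision}.
\end{proof}

\section{Long intervals of subset sums: Proof of Theorem \ref{thm:intervals}}\label{S:intervals}

Let $\psi_m$ be the bump of level $m$ centered at $0$. We shall find a constant $t_0=t_0(\eps)$ and an interval $\Jj$ such that, for all but $\eps|\Jj|$ integers $M\in\Jj$,
\begin{equation}\label{eq:goal}
 \|(1-\psi_{M-t_0})\widehat\mu\|_*\le1/4 .
\end{equation}
This implies the theorem. Indeed, the function with transform $\psi_{M-t_0}\widehat\mu$ is then uniformly within $\|\mu\|_\infty/4$ of $\mu$, and its successive differences are $O(p^{t_0-M}\|\mu\|_\infty)$. So $\mu$ is positive on an interval of length $\gg p^{M-t_0}$ around a point where it is largest.

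Let $\Psi(m,n;E)$ be the maximum of $\|\beta\varphi\,\widehat\mu_{[m,M)}\|_*$, where $\beta$ is a bump of level $m$, and $\varphi$ is a sum of distinct bumps of level $n$ with energy at least $E$ on $[m,n)$. For $m<m'$, the frequencies in the support of $\psi_m-\psi_{m'}$ have leading levels in $[m-1,m']$. If they all have energy at least $E+C$ on $[m,n)$, then
\begin{equation}\label{eq:band}
 \|(\psi_m-\psi_{m'})\widehat\mu\|_*\ll\Psi(m,n;E).
\end{equation}
For $m=k_0$ the same holds with $1$ in place of $\psi_m$. We treat separately the levels close to $M$ and those far from it.

\emph{Levels close to $M$.} Take $\delta$ from Lemma \ref{lem:generic} for the exponent $1/2$, and let $R_0$ and $B_0$ be large constants. For an integer $t$, put
\[
 m=M-t,\qquad W=\lceil B_0\log t\rceil,\qquad n_l=m+(2R_0)^lW.
\]
Call $M$ \emph{$t$-good} if none of $m-1,m,m+1$ lies in $\Xx(W,\delta)$, and no $n_l$ with $l<r$ is $(n_l-m,R_0)$-resonant. By Lemmas \ref{lem:res}(iii) and \ref{lem:generic}, there is $B_1\ge1$ such that, for large $t$, all but a proportion $t^{-2}$ of the integers in any interval of length at least $t^{B_1}$ are $t$-good.

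If $M$ is $t$-good, then \eqref{eq:generating} holds, and the frequencies in the support of $\psi_m-\psi_{m+1}$ have energy at least $\delta W-O(1)$ on $[m,n_0)$. Every frequency has energy $O(W)$ on $[m,n_r)$. So for $E\ge\delta W/2$ and a suitable constant $\Gamma$, the multiplier $\widehat\chi$ in Proposition \ref{prop:stage} equals $1$ on the support of $\beta$. Summing over dyadic ranges of $E$, we obtain for large $t$
\begin{equation}\label{eq:near}
 \|(\psi_{M-t}-\psi_{M-t+1})\widehat\mu\|_*\le t^{-2}.
\end{equation}

\emph{The choice of $\Jj$.} Put $w=\lfloor N^{1/(4B_1)}\rfloor$. Let $R$ be a large integer, and put $\gamma=(2R)^{-r}/10$. We want every $M\in\Jj$ to satisfy the following condition:
\begin{equation}\label{eq:Cantor}
 \text{for every }V\ge2w,\text{ no number in }[M-2V/\gamma,M]\text{ is $(V,R)$-resonant.}
\end{equation}
Let $H=\lfloor e^{c'R}\rfloor$ with $c'$ a small constant. By Lemma \ref{lem:res}(ii), the condition is automatic for $V\ge N/H$.

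Start from $[N/2,N]$. At stage $i\ge0$, divide each surviving interval of length $N/(2H^i)$ into $H$ equal parts. Delete the parts containing an $M$ which violates \eqref{eq:Cantor} for some $V\in[N/H^{i+2},N/H^{i+1}]$. For each of the $O(\log H)$ dyadic ranges of $V$, Lemma \ref{lem:res}(i) confines the relevant resonant numbers to one interval of length $O(V)$. So $O(\gamma^{-1}\log H)$ parts are deleted, which is at most $H/2$ for large $R$. Stop just before the lengths fall below $w$. The surviving intervals satisfy \eqref{eq:Cantor} and fill a proportion at least $N^{-\log2/\log H}$ of $[N/2,N]$.

The integers in $[N/2,N]$ which fail to be $t$-good for some $t\in[w^{1/B_1},w^3]$ form a proportion $O(w^{-1/B_1})$. If $R$ is large enough, they therefore form a proportion $o(1)$ of some surviving interval $\Jj$. Since $|\Jj|\ge w$, the values $t_0<t<w^{1/B_1}$ exclude a further proportion $O(1/t_0)$. Thus, for large $t_0$, all but $\eps|\Jj|$ integers $M\in\Jj$ satisfy \eqref{eq:Cantor}, and satisfy \eqref{eq:near} for $t_0<t\le w^3$. Fix such an $M$. To prove \eqref{eq:goal}, it remains to show that
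\begin{equation}\label{eq:far}
 \|(1-\psi_{M-w^3})\widehat\mu\|_*=o(1).
\end{equation}

\emph{Levels far from $M$.} For an integer $w^3\le t\le M-k_0$, put $t_i'=\lceil(1-\gamma)^it\rceil$ and $m_i=M-t_i'$. We claim that
\begin{equation}\label{eq:induction}
 \Psi(m_i,m_{i+1};E)\le e^{-c_1E/2}\quad\text{if }t_i'\ge t^{1/2}\text{ and }E\ge(t/t_i')^3(\log N)^{2/3}.
\end{equation}
We use downward induction on $i$. If $t_i'<2t^{1/2}$, then $E$ exceeds every possible energy and the claim is vacuous. Otherwise put $n_l=m_i+(2R)^l(m_{i+1}-m_i)$ and $L=2(2R)^r$. Then $n_r\le m_{i+L}$ and $t'_{i+L}\ge t'_i/2$, and \eqref{eq:Cantor} implies \eqref{eq:generating} with $m=m_i$.

By dyadic summation, it suffices to prove the bound $2e^{-c_1E}$ when the bumps in $\varphi$ have energies in $[E,2E)$. Let $B\ge8$ be a large constant, and apply Proposition \ref{prop:stage} with $\Gamma=B^L$. This bounds the part of $\beta\varphi\,\widehat\mu_{[m_i,M)}$ containing the factor $\widehat\chi$ by $e^{-c_1E}$.

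In the part containing $1-\widehat\chi$, insert the partitions of unity of levels $m_{i+2},\dots,m_{i+L}$ one at a time. Stop at the first $l\ge1$ for which the bump of level $m_{i+l+1}$ has energy at least $B^lE$ on $[m_{i+l},m_{i+l+1})$. The terms which never stop are supported where the energy on $[m_i,n_r)$ is at most $\Gamma E$, so they vanish. By \eqref{eq:count}, the terms stopping at $l$ involve at most $\exp(CB^{l-1}E)$ choices of the bumps of levels up to $m_{i+l}$. Each choice contributes $O_L(e^E)\Psi(m_{i+l},m_{i+l+1};B^lE)$. By the induction hypothesis, the total is at most
\[
 \sum_{l\ge1}\exp\big(CB^{l-1}E-c_1B^lE/2\big)\le e^{-c_1E}
\]
if $B$ is large. This proves \eqref{eq:induction}.

Now write $1-\psi_{M-w^3}$ as a telescoping sum of $O(\log N)$ differences $\psi_m-\psi_{m'}$ with $m'-m\le\gamma(M-m)/3$, where $\psi_{k_0}$ is replaced by $1$ in the first. For each of them take $t=M-m$. By \eqref{eq:Stewart}, the frequencies in its support have energy $\gg\log N/\log\log N$ on $[m_0,m_1)$. So by \eqref{eq:band} and \eqref{eq:induction}, each difference contributes $O(\exp(-c_1(\log N)^{2/3}/2))$. This proves \eqref{eq:far}, and with it Theorem \ref{thm:intervals}. \qed

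\section{Resolution of the conjecture: Proof of Theorem \ref{thm:main}}\label{S:final}

Only sufficiency remains to be proved, so assume that $\gcd(D)=1$ and $\sigma\ge1$. If $2\in D$, then the powers of $2$ from $2^k$ onward give all positive multiples of $2^k$, and large powers of an odd base give all residues modulo $2^k$. We may therefore assume that $2\notin D$.

Then \eqref{eq:Lambda} holds. This is clear if $D$ contains $3$, $4$, and one of $5,6,7$. Otherwise we use that $(d-1)/\log d$ is increasing. The sum in \eqref{eq:Lambda} is at least
\[
 \frac3{\log4},\qquad\frac1{\log3}+\frac12\cdot\frac4{\log5},\qquad\text{or}\qquad\frac1{\log3}+\frac1{\log4}+\frac16\cdot\frac7{\log8},
\]
according as $3\notin D$, or $3\in D$ and $4\notin D$, or $3,4\in D$. Each of these exceeds $2.15$.

Let $A=\{a_1<a_2<\cdots\}$ be a cofinite subset of $\Pp(D)$, and put $S_n=a_1+\dots+a_n$ and $s_n=S_n-a_{n+1}$. For $Y\in\Pp(D)$, let $Y+o_d$ be the least power of $d$ which is at least $Y$, and put
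\begin{equation}\label{eq:slack}
 s(Y):=\sum_{d\in D}\frac{Y+o_d}{d-1}-Y=(\sigma-1)Y+\sum_{d\in D}\frac{o_d}{d-1}.
\end{equation}
Summing geometric series gives $s_n=s(a_{n+1})+O(1)$. By \eqref{eq:Baker}, $s(Y)\gg Y/(\log Y)^C$, so $s_n\to\infty$.

Our plan is to show that one missing integer would force too many others. For this we need a supply of scales at which a representation can be continued in two ways. They come from the following arithmetic fact.

\begin{lem}\label{lem:arith}
There is $X_0\in\{1,7\}$ such that $\inf_{Y>X_0}s(Y)>X_0$.
\end{lem}

\begin{proof}
Since $Y+o_d\equiv1\pmod{d-1}$, we have $s(Y)-\sigma\in\Z$. Also $s(Y)>\sigma-1$, so $s(Y)\ge\sigma$. Hence $X_0=1$ works unless $\sigma=1$ and $s(Y)=1$ for some $Y$, which we now assume.

The $o_d$ are distinct, and one of them is $0$. For $i=0,1,2$, let $e_i$ be the base with $o_{e_i}=i$ and put $w_i=1/(e_i-1)$, with $w_i=0$ if there is no such base. Then $1\ge w_1+2w_2+3(1-w_0-w_1-w_2)$, that is,
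\[
 3w_0+2w_1+w_2\ge2 .
\]
Here $e_1$ is coprime to $e_0$ and of the opposite parity, while $e_2$ has the parity of $e_0$. If $e_0\ge5$ and $e_1\ne3$, the left-hand side is at most $3/4+2/3+1/2<2$. If $e_0\ge5$ and $e_1=3$, then $e_0\ge8$, and it is at most $3/7+1+1/3<2$. If $e_0=4$, then $e_1\ne3$ because $3\nmid4^a+1$, and it is at most $1+1/2+1/5<2$. So $e_0=3$. Then $w_2\le1/4$ forces $w_1\ge1/8$, whence $e_1\in\{4,8\}$. Since $8\nmid3^a+1$, we get $Y=3$. As $s(3)=|D|-2$, it follows that $D=\{3,4,7\}$.

For this set we show that $s(Y)\ge8$ when $Y\ge9$. Suppose instead that $3o_3+2o_4+o_7\le42$, and let $3^a,4^b,7^c$ be the three powers $Y+o_d$. Reducing modulo $3$ and $16$ gives
\[
 3^a-4^b\in\{-13,-7,11\},\qquad7^c-4^b\in\{-15,-9,33,39\}.
\]
If $3^a-4^b=11$, then $5o_4+o_7\le9$, so $-1\le7^c-4^b\le9$, which is impossible. If $3^a-4^b=-13$, then reduction modulo $9$ gives $b\equiv1\pmod3$, so $7^c-4^b\equiv3\pmod7$, which is also impossible. If $3^a-4^b=-7$, then $a$ is even, and factoring the difference of squares gives $Y=3^a=9$. But $s(9)=9$.
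\end{proof}

Fix $0<\kappa_0\le1$ with $s(Y)\ge(1+4\kappa_0)X_0$ for $Y>X_0$. Call $X$ a \emph{barrier} if $s_n\ge(1+\kappa_0)X$ whenever $a_{n+1}>X$.

\begin{lem}\label{lem:barrier}
There is $c_2>0$ such that, for large $N$, every interval $\Jj\subseteq[N/2,N]$ of length at least $(\log N)^2$ contains at least $c_2|\Jj|$ integers $j$ for which $X=(1+\kappa_0)X_0p^j$ is a barrier.
\end{lem}

\begin{proof}
Let $\delta>0$ be small. By equidistribution in a closed subgroup of $\T^D$, there are $\gg\delta^{|D|}|\Jj|$ integers $j\in\Jj$ with $\|j\log_dp\|<\delta$ for all $d\in D$. For such $j$, each power $Y>X$ equals $(1+O(\delta))p^jY_0$ for a power $Y_0>X_0$ of the same base.

Suppose that $\log Y_0\le\delta^{-c}$. By \eqref{eq:Baker}, applied to each pair of bases, a perturbation of relative size $O(\delta)$ does not change which powers lie above $Y_0$. Hence
\[
 s(Y)=p^j\big(s(Y_0)+O(\delta Y_0)\big)=\big(1+O(\delta^{1/2})\big)p^js(Y_0),
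\]
which gives the required inequality.

If the inequality fails for a larger $Y$, then \eqref{eq:slack} gives $\|(j+t)\log_qp\|\ll p^{-t}$ for some integer $t\gg\delta^{-c}$. By \eqref{eq:Baker}, $t\ll\log N$, and the $j$ with a given $t$ are $\gg e^{ct}$ apart. So there are $O(\log N+|\Jj|\exp(-c\delta^{-c}))$ such $j$. For small $\delta$ this is at most half of the $j$ under consideration.
\end{proof}

Let $\kappa>0$ be small in terms of $\kappa_0$ and $D$. For large $n$, put $\rho_n=\kappa\inf_{n'\ge n}s_{n'}$ and $\Ii_n=[\rho_n,S_n-\rho_n]$. A \emph{step} from $y\in\Ii_{n+1}$ is a move to $y$ or to $y-a_{n+1}$, and it is \emph{valid} if it lands in $\Ii_n$.

\begin{lem}\label{lem:branch}
A valid step always exists. If $X$ is a large barrier and $\rho_{n'}\ge2X$, then every sequence of valid steps from a point of $\Ii_{n'}$ meets a point with two valid steps, no later than the first step with $a_{n+1}\le X$.
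\end{lem}

\begin{proof}
Let $h$ be the distance from $y\in\Ii_{n+1}$ to the nearer end of $[0,S_{n+1}]$. By symmetry, assume that $h=y$. Then $S_n-y\ge s_n/2\ge\rho_n$, so the step to $y$ is valid. The other step is valid exactly when $h\ge a_{n+1}+\rho_n$. If it is not valid, then $S_n-y>(1-\kappa)s_n$, so the new value of $h$ is at least $\min\{h,(1-\kappa)s_n\}$.

In the absence of a choice, therefore, we still have $h\ge(1-\kappa)(1+\kappa_0)X$ at the first step with $a_{n+1}\le X$. There $\rho_n\le\kappa S_n\ll\kappa X$, so $h\ge a_{n+1}+\rho_n$, and both steps are valid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call an integer in $\Ii_n\setminus\FS(\{a_1,\dots,a_n\})$ a \emph{hole}. Valid steps take holes to holes. Suppose that $\Ii_n$ contains no hole for some large $n$. Since $s_{n'}\ge2\rho_n$ for $n'\ge n$, induction shows that $\FS(A)$ contains every integer in $[\rho_n,S_{n'}-\rho_n]$ for all $n'\ge n$. Then $A$ is complete. So assume, for a contradiction, that $\Ii_n$ contains a hole for every large $n$.

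Choose $\eps$ small, then $\ell$ large, and then $N$ large. Let $\Jj$ be given by Theorem \ref{thm:intervals}, and call $M\in\Jj$ \emph{good} if it satisfies the conclusion of that theorem. Consider the $b$ strips $[j\ell,(j+1)\ell)$ contained in $\Jj$. Write $\Ii^{(j)}$ for the interval $\Ii_n$ with $a_n<p^{j\ell}\le a_{n+1}$, so that $|\Ii^{(j)}|\asymp p^{j\ell}$. A subset of the powers in the $j$-th strip is \emph{valid} for $y\in\Ii^{(j+1)}$ if subtracting its sum takes $y$ into $\Ii^{(j)}$.

Cut $\Ii^{(j+1)}$ into $O(p^\ell)$ pieces of length at most $|\Ii^{(j)}|$. A given subset is valid on an initial or a final segment of each piece. For each piece containing a hole, select the two subsets with the longest initial segments and the two with the longest proper final segments. Let $\Ff_j$ be the family of selected subsets. Every hole has a valid member of $\Ff_j$, and it has two whenever it has two valid subsets. Moreover $|\Ff_j|\le Cp^\ell$, with $C$ independent of $\eps$ and $\ell$.

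Let $M$ be a good level in the $j$-th strip. By the greedy algorithm, every point of $\Ii^{(j+1)}$ is within $O(p^M)$ of a subset sum of the powers with levels in $[M,(j+1)\ell)$. Hence every subinterval of length $Cp^M$ contains $cp^M$ consecutive integers that are not holes, where $c=c(\eps)$. If half of the levels in the strip are good, we can iterate this over a number of well-spaced levels that grows with $\ell$. The proportion of pieces containing holes then tends to $0$ as $\ell\to\infty$. So for large $\ell$, we have $|\Ff_j|\le p^\ell$ for all but $3\eps b$ strips.

Start from a hole at the top of the highest strip, and count the sequences of valid choices from the families $\Ff_j$, taken in descending order. Their sums lie in an interval of length $O(p^{i\ell})$, where $i$ is the index of the lowest strip. By Lemma \ref{lem:Frostman}, their number is at most
\[
 e^{o(b)}\prod_j\max\{1,|\Ff_j|p^{-\ell}\}\le e^{o(b)}C^{3\eps b}.
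\]

On the other hand, Lemma \ref{lem:barrier} supplies $\gg c_2b$ barriers whose levels lie in our strips and are at least $4\ell$ apart. If $X'>X$ are two consecutive ones, then $\rho_n\ge\kappa X'\ge2X$ whenever $a_{n+1}>X'$. By Lemma \ref{lem:branch}, along every sequence of valid choices there is a strip with two valid choices between the first and the third of any three consecutive barriers in this list. So there are at least $2^{c_3b}$ sequences, where $c_3>0$ is independent of $\eps$ and $\ell$. For small $\eps$ the two bounds are contradictory. Hence every cofinite subset of $\Pp(D)$ is complete.
\end{proof}

\begin{rmk}\label{rmk:infinite}
Let $D$ be infinite, with no two elements being powers of the same integer. If $\gcd(D)=1$ and $\sigma>1$, then Theorem \ref{thm:main} applies to a finite subset, so $\Pp(D)$ is strongly complete. The remaining assertions of the conjecture do not extend to infinite sets. Melfi \cite{Melfi} showed that \eqref{eq:sigma} is then not necessary.

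Nor is $\sigma=1$ sufficient. Start with $D_1=\{3,5\}$. Given a finite set $D_i$ of primes with sum $\sigma_i<1$, Pomerance's observation provides an integer $n_i>i$ outside $\FS(\Pp(D_i))$. Adjoin primes exceeding $n_1,\dots,n_i$ to obtain $D_{i+1}$ with $(1+\sigma_i)/2<\sigma_{i+1}<1$. The union $D$ has $\sigma=1$, and $\FS(\Pp(D))$ misses every $n_i$.
\end{rmk}

\end{document}
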